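\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,a4}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\La}{\Lambda}
\newcommand{\Om}{\Omega}
\newcommand{\si}{\sigma}
\newcommand{\ka}{\kappa}
\newcommand{\pf}{\noindent{\bf Proof:} }
\newcommand{\qed}{\hfill\rule{3mm}{3mm}\medskip}
\newtheorem{Lemma}{Lemma}
\newtheorem{Remark}{Remark}
\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}

\begin{document}
\title{Clustering bounds and mean-field critical behavior for $O(n)$ spin systems in high dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}
\parbox{11.8cm}{\small
{\bf Abstract.}
We prove that the ordering transition of the nearest-neighbor $O(n)$ model on $\Z^d$ is sharp and continuous, for every $n$ and all sufficiently large $d$. Below the critical inverse temperature, all cumulants obey $l^1$-clustering bounds uniformly in the volume and the external field. Above it, there is spontaneous magnetization. Near it, the susceptibility, magnetization and pressure have the asymptotics of Landau theory. We also show that the critical point has an expansion in $1/d$ to all orders. The proof uses no correlation inequality other than the infrared bound, and so covers the classical Heisenberg model.}
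\end{center}

\tableofcontents

\section{Introduction}

Fix an integer $n\ge1$. Each site $x$ of a finite set $\La\subset\Z^d$ carries a spin $S_x\in\R^n$ of length $\sqrt n$, and $dS$ denotes the uniform probability measure on that sphere. At inverse temperature $\beta\ge0$ and in the field $h\in(\R^n)^\La$, the partition function is
\[
Z_\La(\beta,h)=\int\prod_{x\in\La}dS_x\
\exp\Big(\frac{\beta}{2d}\sum_{\{x,x'\}}S_x\cdot S_{x'}+\sum_x h_x\cdot S_x\Big),
\]
where the first sum runs over the nearest-neighbor pairs in $\La$. The cases $n=1,2,3$ are the Ising, XY and Heisenberg models. With this normalization, mean-field theory places the transition at $\beta=1$.

The {\it cumulants}, or truncated correlations, are the $k$-linear forms on $\R^n$
\[
\ka_k(x_1,\ldots,x_k)=\frac{\partial^k\log Z_\La}{\partial h_{x_1}\cdots\partial h_{x_k}}\ .
\]
We write $|\cdot|$ for the operator norm of such a form, and $\tau(x_1,\ldots,x_k)$ for the least number of edges in a connected subgraph of the lattice containing the given sites. For $h\in\R$, let $P(\beta,h)=\lim|\La|^{-1}\log Z_\La$ be the pressure in the constant field $he_1$. For $h\geq0$, the magnetization $M(\beta,h)$ is its right derivative in $h$. Thus $M(\beta,0)$ is the spontaneous magnetization.

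For $d>4$ one expects a single value $\beta_c$ to separate three regimes:
\begin{itemize}
\item $\beta<\beta_c$, with a unique Gibbs state and exponential clustering;
\item $\beta=\beta_c$, with no spontaneous magnetization and with mean-field exponents;
\item $\beta>\beta_c$, with long range order.
\end{itemize}
For $n\ge3$, as far as we know, this picture has not been established in any dimension. We prove it when $d$ is large.

Precisely, for each $n\geq1$ there is a $d_0(n)$ such that, for every $d\ge d_0(n)$, the following theorems hold with suitable numbers
\[
\beta_c=1+O(1/d),\qquad c_2=1+O(1/d),\qquad c_4=\frac1{n+2}+O(1/d).
\]

\begin{Theorem}\label{thmclust}
There are constants $C,c,p_0>0$, depending at most on $n$, such that for all $\beta<\beta_c$, all finite $\La\subset\Z^d$, all $h\in(\R^n)^\La$, all $k\ge2$ and all $x_1\in\La$,
\[
\sum_{x_2,\ldots,x_k\in\La}|\ka_k(x_1,\ldots,x_k)|\ e^{c(\beta_c-\beta)\tau(x_1,\ldots,x_k)}
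\le k!\times\left[\frac{C}{(\beta_c-\beta)^{p_0}}\right]^k .
\]
The infinite volume Gibbs state is unique for $\beta<\beta_c$.
\end{Theorem}

\begin{Theorem}\label{thmchi}
For $\beta<\beta_c$ and $h=0$, let $\hat G_\beta(\xi)=\sum_x\langle S_0^1S_x^1\rangle e^{i\xi\cdot x}$ and $\chi(\beta)=\hat G_\beta(0)$. Then
\[
\chi(\beta)\sim\frac1{c_2(\beta_c-\beta)}\qquad\mbox{as }\beta\uparrow\beta_c .
\]
Moreover, uniformly in $\beta<\beta_c$ and $\xi\in[-\pi,\pi]^d$,
\[
\frac1{\hat G_\beta(\xi)}=\frac1{\chi(\beta)}+\big(\beta+O(1/d)\big)\ \frac1d\sum_{i=1}^d(1-\cos\xi_i).
\]
\end{Theorem}

\begin{Theorem}\label{thmmag}
One has $M(\beta,0)>0$ if and only if $\beta>\beta_c$. For $h\ge0$ put $\rho=|\beta-\beta_c|+h^{2/3}$, and let $m_*$ be the maximizer on $[0,\infty)$ of
\[
\mathcal L(m)=\frac{c_2}2(\beta-\beta_c)m^2-\frac{c_4}4m^4+hm .
\]
There is a polynomial $P_*$ of degree at most two such that, as $\rho\to0$,
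\[
M(\beta,h)=m_*+o(\rho^{1/2}),\qquad P(\beta,h)=P_*(\beta)+\mathcal L(m_*)+o(\rho^2).
\]
In particular $M(\beta,0)\sim\sqrt{c_2(\beta-\beta_c)/c_4}$ as $\beta\downarrow\beta_c$, and $M(\beta_c,h)\sim(h/c_4)^{1/3}$ as $h\downarrow0$.
\end{Theorem}

\begin{Theorem}\label{thmexp}
There are numbers $\alpha_i(n)$ such that, for every $q\geq1$,
\[
\beta_c=1+\sum_{i=1}^{q-1}\alpha_i(n)\,d^{-i}+O(d^{-q})\qquad\mbox{as }d\to\infty .
\]
\end{Theorem}

\begin{Remark}
The $d_0(n)$ produced by the proof is very large, and we have not tried to estimate it. The dimensions $5\le d<d_0(n)$ are not covered.
\end{Remark}

For the Ising model the three regimes are well understood. Sharpness was proved in~\cite{ABF}, and the mean-field exponents for $d>4$ in~\cite{Aiz,AF}. The lace expansion~\cite{Sakai} gives the critical two-point function in high dimension. For $n=2$ one still has Ginibre's inequalities~\cite{Ginibre}, and part of the theory carries over~\cite{Fro,FFS,BHH}. These works depend on correlation inequalities or geometric representations which are special to $n\le2$. See~\cite{PS} for a survey of the situation when $n\geq3$.

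For general $n$, the infrared bound of Fr\"ohlich, Simon and Spencer~\cite{FSS} gives long range order for $\beta>1+O(1/d)$. The closest results to ours are those of Kesten and Schonmann~\cite{KS} and of Biskup and Chayes~\cite{BC}, who showed that the magnetization approaches its mean-field value as $d\to\infty$. At fixed $d$ their errors do not vanish near the transition. They do not exclude a small jump, an intermediate phase, or several transitions, and they give no exponents. Renormalization group methods do reach the critical point for all $n$ (see e.g.~\cite{BBS} for $d=4$), but for weakly coupled $|\varphi|^4$ fields. The series in Theorem~\ref{thmexp} was derived formally by Fisher and Gaunt~\cite{FG} for $n=1$, and by Gerber and Fisher~\cite{GF} for all $n$. Its analogues for self-avoiding walks and percolation are treated in~\cite{HS}.

Our starting point is the work of Abdesselam, Procacci and Scoppola~\cite{APS}. They bound the cumulants of a massive spin system in $l^1$, by $k!$ times a $k$-th power, by interpolating the couplings, expanding in trees, and summing each tree from its leaves to a pinned root. We apply this idea with the full two-point function, in an arbitrary field, on the lines of the trees. Near $\beta_c$ the resulting bounds lose large powers of the susceptibility. The point of this article is that such a loss is harmless in high dimension. We reach $\beta_c$ through couplings whose increments are long random walk kernels. Such an increment changes the irreducible part of the free energy by a single loop. The loop is bounded by an $l^1$ norm of cumulants times the {\it supremum} of the kernel, and for large $d$ this supremum beats the loss.

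Several other ideas are borrowed. We use the tree formula in the differential form of Brydges and Kennedy~\cite{BK}, which is Polchinski's equation~\cite{Pol}, together with their majorant argument. Its stochastic interpretation is reviewed in~\cite{BBD}. The irreducible part is that of Vaks, Larkin and Pikin~\cite{VLP}, and its one-loop flow equation is a variant of Wetterich's~\cite{Wet,KK}. The continuity argument is of the kind used in the lace expansion~\cite{Slade}, as is the subtraction of moments in Lemma~\ref{division}~\cite{HHS}. The variational argument of \S\ref{lowsec} is that of~\cite{BC}, applied to a renormalized potential. Proposition~\ref{mainprop} plays the role which the inequality of Ding, Song and Sun~\cite{DSS} plays for the Ising model.

We end with some notation. We write $|x|$ for the graph distance from $x$ to the origin, and $D(x,x')=\frac1{2d}{\bf 1}\{|x-x'|=1\}$. Translation invariant kernels are identified with functions of one site, and a hat denotes the Fourier transform. An integer $q\ge5$ is fixed throughout; $q=5$ suffices for Theorems~\ref{thmclust}--\ref{thmmag}. Positive constants $C,c$, and those in $O(\cdot)$, depend only on $n$, $q$ and any displayed subscripts. The dimension $d$ is assumed large compared with these constants.

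\section{Preliminaries}

\subsection{Basic properties of the model}

Let $w(y)=\log\int e^{y\cdot S}dS$ for $y\in\R^n$. The product formula for Bessel functions gives $w(y)=\sum_i\log(1+|y|^2/z_i^2)$, where the $\sqrt n\,z_i$ are the positive zeros of the Bessel function of order $\frac n2-1$. Since $w''(0)$ is the identity, $\sum_i2/z_i^2=1$. Put
\[
v(y)=\sum_i\frac{2|y|^2}{z_i^2(z_i^2+|y|^2)},\qquad\mbox{so that}\qquad c\min(|y|^2,1)\le v(y)\le1 .
\]
Differentiating the series for $w$, one finds
\begin{equation}\label{single}
w'(y)=(1-v(y))\,y,\qquad v(y)\le 1-w''(y)\le3v(y).
\end{equation}
Indeed, the transverse eigenvalue of $1-w''$ is $v$. The radial one is obtained by multiplying the $i$-th term of $v$ by $(3z_i^2+|y|^2)/(z_i^2+|y|^2)$. Also $w''\ge0$, since it is a covariance.

As $S$ is bounded, $e^{w(y+\zeta)-w(y)}$ lies within $\frac12$ of $1$ for complex $|\zeta|\le c$. Hence $|w^{(k)}(y)|\le k!\,C^k$ for all $y$ and all $k\ge1$. The fourth derivative of $w$ along $e_1$ at the origin equals $-6/(n+2)$.

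From now on, unless stated otherwise, $\La$ is the torus $(\Z/L\Z)^d$ with $L$ even and large. For a real symmetric kernel $J$ let
\[
W_J(h)=\log\int\prod_xdS_x\ e^{\frac12(S,JS)+(h,S)} .
\]
Its derivatives are again denoted by $\ka_k$, and we put $m=\ka_1$ and $G=\ka_2$. Our model is the case $J=\beta D$. If $J$ depends on a parameter, then
\begin{equation}\label{flowW}
\dot W=\tfrac12\Tr(\dot JG)+\tfrac12(m,\dot Jm).
\end{equation}

We will use the infrared bound~\cite{FSS} in the following form. For $J=\beta D$, any constant field, and any nonzero momentum $\xi$ of the torus,
\begin{equation}\label{IR}
\frac1{|\La|}\Big\langle\Big|\sum_xe^{i\xi\cdot x}S_x\Big|^2\Big\rangle\le\frac{n}{\beta(1-\hat D(\xi))}\ .
\end{equation}

\subsection{Pinned norms}\label{norms}

A {\it tensor} is a function $X(x_1,\ldots,x_k)$ of sites whose values are multilinear forms. For $a\ge0$ set
\[
\|X\|_a=\max_i\ \max_{x_i}\sum_{(x_l)_{l\ne i}}|X(x_1,\ldots,x_k)|\,e^{a\tau(x_1,\ldots,x_k)} .
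\]
For a number ($k=0$) set $\|X\|_a=|X|/|\La|$. For a kernel ($k=2$) we also use the largest entry $|X|_\infty$, and the submultiplicative row norm $\|X\|_a'$, in which only the first site is pinned.

If two tensors share a site variable, the norm of their product is at most the product of their norms. This remains true if one vector index of the first is contracted with one of the second, and each further contraction costs at most a factor $n$. Summing over a site variable does not increase the norm. Thus any {\it connected product} of tensors is bounded by the product of their norms. A factor $Q$ which is not needed for connectedness may instead be bounded by $|Q|_\infty$. In particular
\begin{equation}\label{loop}
\|\Tr(QX)\|_a\le C\,|Q|_\infty\,\|X\|_a ,
\end{equation}
where $X$ may have site variables besides the two which are traced.

\subsection{Random walk estimates}

\begin{Lemma}\label{heat}
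Let $N\ge1$ be an integer and $d\ge8N$. On $\Z^d$ one has $|D^{2k}|_\infty\le C_kd^{-k}$, and
\[
|D^\ell|_\infty\le C_N\,d^{-q}\ell^{-N}\qquad\mbox{for all }\ell\ge4(q+N).
\]
\end{Lemma}

\pf
The largest entry of $D^{2k}$ is the diagonal one. The steps of a closed walk can be matched in opposite pairs, which gives the first bound. Next, project the walk on its first $4N$ coordinates. The Fourier transform of one step of the projected walk is $1-\frac1d\sum_{i\le4N}(1-\cos\xi_i)\ge0$. Therefore
\[
|D^\ell|_\infty\le\Big(\int_{-\pi}^{\pi}e^{-\frac\ell d(1-\cos\xi)}\frac{d\xi}{2\pi}\Big)^{4N}\le C_N(d/\ell)^{2N}.
\]
Since $|D^\ell|_\infty$ is nonincreasing in $\ell$, it is also at most $C_Nd^{-2(q+N)}$. Take the geometric mean of the two bounds.
\qed

\begin{Lemma}\label{division}
Let $Q:\Z^d\to\R$ be invariant under permutations and reflections of the coordinates, and suppose $s=\sum_x|Q(x)||x|^3<\infty$. Then $Q=\hat Q(0)-(1-D)E$ for a translation invariant kernel $E$ with $\|E\|_0\le Cds$.
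\end{Lemma}

\pf
Let $b=\sum_xQ(x)\sum_ix_i^2$ and $Q_1=Q-\hat Q(0)+b(1-D)$. By symmetry all moments of $Q_1$ of degree at most two vanish, and $\sum_x|Q_1(x)||x|^3\le2s$.

Translation by $x$ is the operator $\prod_i(1+\nabla_i)^{x_i}$, where $\nabla_i$ is the forward difference. By the discrete Taylor formula it equals a polynomial of degree two in $x$ with operator coefficients, plus at most $C|x|^3$ translates of operators $\pm\nabla_i\nabla_j\nabla_k$. Hence $Q_1$ is a combination of translated third differences of total weight at most $Cs$.

The kernel $p_t=e^{-t(1-D)}$ is a product of unimodal one-dimensional kernels at time $t/d$. So $\|\nabla_ip_t\|_0\le\min(2,C\sqrt{d/t})$. Writing $p_t=p_{t/3}^3$ gives
\[
\|Q_1p_t\|_0\le Cs\min(1,(d/t)^{3/2}).
\]
Thus $E_1=\int_0^\infty Q_1p_t\,dt$ satisfies $(1-D)E_1=Q_1$ and $\|E_1\|_0\le Cds$. Take $E=b-E_1$.
\qed

The lemma also holds on the torus. Lift $Q$ to $\Z^d$ by sharing each value equally among the shortest representatives, and periodize $E$.

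\subsection{The tree bound with full propagators}

\begin{Lemma}\label{tree}
Let $J(t)$, $t_0\le t\le t_1$, be a piecewise linear path of real symmetric kernels with $J(t_0)=0$. Fix $a\ge0$ and put
\[
N_k(t)=\sup_h\|\ka_k\|_a,\qquad b(t)=2\|\dot J(t)\|_a,\qquad
\Theta(t)=\exp\int_{t_0}^tbN_2 .
\]
Then for all $k\ge3$,
\[
N_k(t_1)\le k!\,\Big[C\Big(1+\int_{t_0}^{t_1}b\Big)\Theta(t_1)^3\Big]^k .
\]
\end{Lemma}

\pf
The kernel $Q=\dot J+\|\dot J\|_0$ is positive semidefinite, and $\|Q\|_a\le b$. Since $\Tr\,G+(m,m)=n|\La|$, replacing $\dot J$ by $Q$ changes the right side of (\ref{flowW}) by a constant. Differentiating $k$ times in $h$, we get
\[
\dot\ka_k=\mathcal A_t\ka_k+X_k,\qquad
X_k=\frac12\sum_{\emptyset\ne I\subsetneq\{1,\ldots,k\}}\big(\ka_{|I|+1}(x_I,\cdot),\,Q\,\ka_{k-|I|+1}(\cdot,x_{I^c})\big),
\]
where $\mathcal A_t=\frac12\Tr(Q\partial_h^2)+(Qm,\partial_h)$.

Let $H_s$ be the diffusion with generator $\mathcal A_{t-s}$ started at $h$. In finite volume its drift and all the $\ka_k$ are bounded, with bounded derivatives. So It\^o's formula gives
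\[
\ka_k(t,h)=\mathbb E\,\ka_k(t_0,H_{t-t_0})+\int_{t_0}^t\mathbb E\,X_k(s,H_{t-s})\,ds .
\]
Taking norms yields, for $k\ge3$,
\[
N_k(t)\le N_k(t_0)+\int_{t_0}^tb\,\Big[kN_2N_k+\frac12\sum_{i=2}^{k-2}\binom ki N_{i+1}N_{k-i+1}\Big].
\]

Put $u_k=\Theta^{-k-1}N_{k+1}/k!$ for $k\geq2$, and use $s=\int_{t_0}^tb\Theta^2$ as time. By Gronwall's lemma,
\[
u_k(s)\le u_k(0)+\frac{k+1}2\int_0^s\sum_{\substack{i+i'=k+1\\ i,i'\ge2}}u_iu_{i'} .
\]
At $t_0$ the spins are independent, so $N_k(t_0)\le k!\,C^k$. Choose a constant $K$ such that $u_k(0)\le K(32K)^{k-2}/(2k^2)$ for all $k\geq2$. We claim that
\[
u_k(s)\le K\,[32K(1+s)]^{k-2}/k^2 .
\]
This is clear for $k=2$. For $k\ge3$ it follows by induction, using $\sum(ii')^{-2}\le8/k^2$ and $(k+1)/(k-2)\le4$. Since $s\le\Theta^2\int b$, the lemma follows.
\qed

\section{The regularized models}

\subsection{The interpolation of the couplings}

Lemma~\ref{onescale} below produces an absolute integer $p_6$. Put $N=p_6+10$ and, for $j\ge0$,
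\[
\ell_j=4(q+N)2^j,\qquad\mu_j=\frac1{20\,\ell_j},\qquad a_j=\frac{\mu_j}{200},\qquad J_j=\beta D-\mu_jD^{\ell_j}.
\]
Set also $J_{-1}=0$. The term $\mu_jD^{\ell_j}$ gives the long wavelength modes a mass of order $\mu_j$.

The {\it path of depth $j$} is the piecewise linear path $J(t)$, $-1\le t\le j$, with $J(i)=J_i$ at the integers. We call $[i-1,i]$ its {\it segment} $i$. The {\it closed} path of depth $j$ is defined in the same way, except that its endpoint $J_j$ is replaced by $\beta D$. We always assume $\frac12\le\beta\le1+\frac{\mu_0}2$, except that the closed path of depth $0$ is used for $0\le\beta<\frac12$. The side $L$ is large in terms of the depth.

We list the properties of these paths that will be needed. For a kernel $X$ write $[X]_a=\max_x\sum_{x'}|X(x,x')|(e^{a|x-x'|}-1)$. Note that $D-D^\ell=(1-D)(D+\cdots+D^{\ell-1})$. On segment $j$ we therefore have
\begin{equation}\label{path1}
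\begin{gathered}
J=\hat J(0)D+(1-D)E_J,\qquad\hat J(0)\ge0,\qquad\|E_J\|_0\le\tfrac1{20},\\
\|J\|_{a_j}\le2,\qquad[J]_{a_j}\le3a_j .
\end{gathered}
\end{equation}
On segment $0$ we have $\|\dot J\|_{a_0}\le2$ and $|\dot J|_\infty\le1/d$. On segment $j\ge1$ the kernel $\dot J$ does not depend on $\beta$ and, by Lemma~\ref{heat},
\begin{equation}\label{path2}
\|\dot J\|_{a_j}\le4\mu_j,\qquad|\dot J|_\infty\le Cd^{-q}2^{-Nj}.
\end{equation}

To handle large fields we also introduce decoupling parameters $\si\in[0,1]^\La$. For a kernel $X$ write $X^\si(x,x')=\si_xX(x,x')\si_{x'}$. In this section $W$, $m$, $G$ and $\ka_k$ refer to the coupling $J(t)^\si$. We denote by $\chi(t)$ the susceptibility $\sum_x\langle S_0^1S_x^1\rangle$ at $h=0$ and $\si=1$.

Our aim is to establish the following property, for $t$ in segment $j$.
\begin{quote}
{\bf (H)} For all $h$ and $\si$, the kernel $1+J^\si G$ has an inverse $Y$, and
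\[
\|Y\|_{a_j}\le10,\qquad\|G\|_{a_j}\le400/\mu_j .
\]
\end{quote}

\begin{Proposition}\label{mainprop}
Call a path {\em admissible} up to time $t$ if $\chi(s)\le4/\mu_i$ whenever $s\le t$ lies in segment $i$. In that case {\rm (H)} holds up to time $t$.
\end{Proposition}

\subsection{The irreducible part}

Assume (H). The map $h\mapsto y=h+J^\si m(h)$ has the invertible Jacobian $1+J^\si G$. It is proper, since $m$ is bounded, so it is a diffeomorphism of $(\R^n)^\La$. Define
\[
\Om(y,\si)=W(h)+\tfrac12(m,J^\si m)-\sum_xw(y_x).
\]
The differential of the first two terms is $(m,dy)$. With primes denoting $y$-derivatives, it follows that
\begin{equation}\label{Adef}
m=w'+\Om',\qquad A:=\frac{\partial m}{\partial y}=w''+\Om'',\qquad Y=1-J^\si A,\qquad G=A+AJ^\si G .
\end{equation}

Now vary the coupling by $\delta J^\si$ at fixed $y$. Then $\delta h+J^\si\delta m=-(\delta J^\si)m$, and (\ref{flowW}) gives
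\begin{equation}\label{flowO}
\delta\Om=\tfrac12\Tr(\delta J^\si\,G).
\end{equation}
The tree term has cancelled, and only the loop remains.

The function $\Om$ vanishes at $t=-1$. It is $O(n)$ invariant, and in particular even in $y$. It does not depend on $y_z$ when $\si_z=0$.

Below, $G$ is regarded as a function of $(y,\si)$, and derivatives in $t$ or $\beta$ are taken at fixed $(y,\si)$. If $X$ is a tensor depending on $(y,\si)$, its $i$-th derivative $\partial^iX$ in these variables is a tensor with $i$ more sites. We set
\[
\|X\|_{a,k}=\max_{0\le i\le k}\ \sup_{y,\si}\|\partial^iX\|_a .
\]

\subsection{The estimates}

Throughout this subsection we assume that (H) holds up to a time $t$ in segment $j$.

\subsubsection{The bound on a single scale}

\begin{Lemma}\label{onescale}
At time $t$, for all $k\geq1$,
\begin{equation}\label{cumul}
\sup_{h,\si}\|\ka_k\|_{a_j}\le k!\,\big(Ce^{9600j}\big)^k .
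\end{equation}
Moreover $\|\partial_\beta^iG\|_{a_j,k}\le C_k2^{p_kj}$ for $0\le i\le2$, where $p_k$ is an integer depending only on $k$.
\end{Lemma}

\pf
Apply Lemma~\ref{tree} to the path $J^\si$ with $a=a_j$. We have $\int b\le C$. Segment $0$ contributes a constant to $\log\Theta$. By (H) and (\ref{path2}), each later segment contributes at most $3200$. This proves (\ref{cumul}) for $k\ge3$, and the cases $k=1,2$ are immediate.

Derivatives in $y$ are computed from
\[
\partial_y\ka_k=\ka_{k+1}Y,\qquad\partial_yY=-YJ^\si(\partial_yG)Y .
\]
If $\delta$ is a derivative in $\si_z$ or in $\beta$, then (\ref{Adef}) and (\ref{flowO}) give
\[
\delta G=(1+GJ^\si)\,\delta A\,(1+J^\si G)+G\,\delta J^\si\,G,\qquad
\delta A=\tfrac12\partial_y^2\,\Tr(\delta J^\si G).
\]
The derivatives of $J^\si$, viewed as tensors, have bounded norms. By induction, each derivative of $G$ is a finite sum of connected products of cumulants and of tensors of bounded norm. The number and the orders of the cumulants depend only on the order of the derivative. Now use (\ref{cumul}) and \S\ref{norms}.
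\qed

The exponent $p_6$ does not depend on $N$, so our choice of $N$ is not circular. Combining the lemma with (\ref{loop}), (\ref{path2}) and (\ref{flowO}), we obtain the central estimate. For $0\le i\le2$,
\begin{equation}\label{central}
\|\partial_\beta^i\dot\Om\|_{a_j,6}\le\delta_j,\qquad\mbox{where }\ \delta_0=\frac Cd\ \mbox{ and }\ \delta_j=Cd^{-q}2^{-10j}\ \mbox{ for }j\ge1 .
\end{equation}
In particular $\|\Om\|_{a_j,6}\le C/d$. On segment $0$ the same argument gives $\|\Om\|_{a_0,k}\le C_k/d$ for every $k$.

\subsubsection{The diagrams of the first scale}

The bound $C/d$ on segment $0$ is not small enough for our purposes, and we need to know the shape of that contribution. A {\it diagram} is a function
\[
F(y,\si)=\sum_{x:V\to\La}\ \prod_{\{u,u'\}\in\mathcal E}D(x_u,x_{u'})\prod_{u\in V}f_u(y_{x_u},\si_{x_u}).
\]
Here $(V,\mathcal E)$ is a connected multigraph with at least one edge and no bridge. Each $f_u$ is a polynomial in $\si$ and in the partial derivatives of $w$ of order at least two.

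For a fixed diagram, and $L>|\mathcal E|$, we will use two facts.
\begin{itemize}
\item[(D1)] Let $i\ge2$. The sum of $|\partial^iF(x,z,\ldots)|$ over all sites other than $x$ and $z$ is at most $C_{F,i}\,d^{-1}\sum_{l=0}^{|\mathcal E|}D^l(x,z)$. To see this, choose a spanning tree, bound the other edges by $\frac1{2d}$, and sum along the tree.
\item[(D2)] The number of maps $x$ which send a given vertex to $0$ and edges to edges is a polynomial in $d$ of degree at most $|\mathcal E|/2$. Indeed, every edge lies on a cycle, so each coordinate direction which is used at all is used by at least two edges. If two vertices are sent to sites at distance at least two, then $|\mathcal E|\ge4$, because they are joined by two edge-disjoint paths. Hence $\sum_{|x|\ge2}|F''(0,x)||x|^3\le C_Fd^{-2}$.
\end{itemize}

\begin{Lemma}\label{diagrams}
Let $j=0$. For all $r,k\ge1$ there is a finite linear combination $\mathcal F$ of diagrams such that $\|\Om-\mathcal F\|_{a_0,k}\le C_{r,k}d^{-r}$. Its coefficients are polynomials in $t$ and $\beta$. The graphs, the vertex functions and the coefficients do not depend on $d$ or $L$.
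\end{Lemma}

\pf
For $r=1$ take $\mathcal F=0$. Assume the claim for $r$ and all $k$. Write $J=sQ$, where $s=t+1$ and $Q$ is a polynomial in $D$ without constant term. Iterating $G^\si=A^\si+A^\si JG^\si$ in (\ref{flowO}) gives, for any $R\geq1$,
\[
2\dot\Om=\sum_{i=1}^Rs^{i-1}\Tr\,(QA^\si)^i+s^R\,\Tr\big[(QA^\si)^RQG^\si\big].
\]
Expand $A^\si=B+(\Om'')^\si$, where $B$ is the block diagonal kernel $\si_x^2w''(y_x)$.

Consider the last term, and distribute at most $k$ derivatives over its factors. A term with more than $r$ factors $\Om''$ is $O(d^{-r-1})$. If $R$ is large in terms of $r$ and $k$, every other term contains a string $QBQ\cdots BQ$ with at least $2r+2$ factors $Q$ and no derivative. By Lemma~\ref{heat} the entries of this string are $O(d^{-r-1})$. The remaining factors form a connected product of bounded norm, so (\ref{loop}) applies.

In the finite sum, insert the decomposition of $\Om$ of order $r$, with $k+2$ derivatives. A term containing the remainder is $O(d^{-r-1})$, by (\ref{loop}) and $|Q|_\infty\le1/d$. Each of the other terms is a ring of paths, single vertices and bridgeless graphs, and so is a combination of diagrams. Integration in $s$ completes the induction.
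\qed

Take $r=q$ and $k=4$, and add the contributions of the later segments. By (\ref{central}) and the inequality $(1+\tau)^5\le Ca_i^{-5}e^{a_i\tau}$, we obtain for any $j$ a decomposition
\begin{equation}\label{split}
\Om=\mathcal F+\mathcal R,\qquad\max_{2\le i\le4}\ \sup_{y,\si}\big\|(1+\tau)^5\,\partial^i\mathcal R\big\|_0\le Cd^{-q}.
\end{equation}

Let $\Pi=\Om''(0,1)$. This is a scalar kernel with all the symmetries of the lattice. Put $\varpi=\hat\Pi(0)=O(1/d)$. The restriction of $\Pi$ to $|x|\le1$ is a combination of $1$ and $D$ with coefficients $O(1/d)$. By (D2) and (\ref{split}), Lemma~\ref{division} applies to the rest of $\Pi$ with $s=O(d^{-2})$. Hence
\begin{equation}\label{Pi}
\Pi=\varpi-(1-D)E_\Pi,\qquad\|E_\Pi\|_0\le C/d .
\end{equation}
At $y=0$ and $\si=1$, equation (\ref{Adef}) reads
\begin{equation}\label{dyson}
\frac1{\hat G(\xi)}=\frac1{1+\hat\Pi(\xi)}-\hat J(\xi),\qquad\mbox{and so}\qquad\frac1{\chi(t)}=\frac1{1+\varpi}-\hat J(0).
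\end{equation}

\subsubsection{The two-point function in an arbitrary field}

A field at the site $z$ lowers the variance of $S_z$, which acts as a killing rate for a random walk. It also changes $\Om''$, with no definite sign. We show that the first effect dominates the second.

\begin{Lemma}\label{improve}
If $\chi(t)\le4/\mu_j$, then $\|Y\|_{a_j}\le5$ and $\|G\|_{a_j}\le200/\mu_j$ at time $t$, for all $h$ and $\si$.
\end{Lemma}

\pf
We have $\|A\|_{a_j}\le2$, so the bound on $Y$ follows from (\ref{Adef}).

Put $\nu=1-(1+\varpi)\hat J(0)=(1+\varpi)/\chi(t)$. Then $\mu_j/5\le\nu\le1$. Fix $(y,\si)$, let $B_x=\si_x^2w''(y_x)$, and define $v_x$ by $1-v_x=\si_x^2(1-v(y_x))$. By (\ref{single}),
\[
|B_x|\le1-v_x,\qquad|1-B_x|\le3v_x,\qquad 1-\si_x+\min(|y_x|^2,1)\le Cv_x .
\]

\noindent{\bf 1st step: the killed walk.}
Let $H=1-(1-\nu)BD$. The entries of $H^{-1}$ are bounded in norm by those of the nonnegative scalar kernel
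\[
\Gamma=\big(1-(1-\nu)(1-v)D\big)^{-1}.
\]
The kernel $\Gamma$ maps the function $u=\nu+v-\nu v\ge\max(\nu,v)$ to the constant $1$. Also $\Gamma(1-D)=1-\Gamma uD$. So every row $\gamma$ of $\Gamma$ satisfies
\begin{equation}\label{rows}
\sum_x\gamma(x)\le\frac1\nu,\qquad(\gamma,v)\le1,\qquad\sum_x|(1-D)\gamma|(x)\le2 .
\end{equation}
From the identity $B(1-D)=H-(1-B)-\nu BD$ we then get
\begin{equation}\label{maxreg}
\|H^{-1}(1-B)\|_0'\le3,\qquad\|H^{-1}B(1-D)\|'_0\le5 .
\end{equation}

\noindent{\bf 2nd step: the change in the irreducible part.}
Let $\Delta=(\Om'')^\si-\Pi$. We claim that
\begin{equation}\label{claim}
\|H^{-1}\Delta\|_0'\le C/d .
\end{equation}
Let $\mathcal Z=\{z:|y_z|>1\}$. We pass from $(y,\si)$ to $(0,1)$ in four moves:
\begin{itemize}
\item lower $\si$ linearly to $0$ on $\mathcal Z$;
\item set $y=0$ on $\mathcal Z$, which leaves $\Om''$ unchanged;
\item raise $\si$ linearly to $1$ everywhere;
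\item scale the remaining field to $0$.
\end{itemize}
In the first and third moves, $\si_z$ changes by at most $Cv_z$. In the last move we use Taylor's formula to second order, with $\Om'''(0,1)=0$ and $|y_z||y_{z'}|\le C(v_z+v_{z'})$. Finally, $1-\si_x\si_z\le C(v_x+v_z)$. Altogether,
\[
\sum_{x'}|\Delta(x,x')|\le\frac Cd\,v_x+C\sum_zK(x,z)v_z .
\]
Here $K$ is a sum of a bounded number of averages, along these moves, of the kernels obtained by summing $|\partial^i\Om(x,z,\ldots)|$, $2\le i\le4$, over the other sites.

We must show that $(\gamma,Kv)\le C/d$. Split $\Om$ as in (\ref{split}). By (\ref{rows}) we have $(\gamma,D^lv)\le1+2l$. So, by (D1), the diagrams contribute at most $C/d$.

For the remainder, let $K_r$ be the part of its kernel with $|x-z|=r$. The row and column sums of $K_r$ are at most $Cd^{-q}(1+r)^{-5}$, which settles the case $r=0$. For $r\ge1$, let $Q_r$ be the periodization of the probability distribution on $\Z^d$ proportional to $e^{-|x|/r}$. That distribution has third moment at most $C(dr)^3$. Put $\eta=|(1-Q_r)\gamma|$. Lemma~\ref{division} and (\ref{rows}) give $\sum_x\eta(x)\le Cd^4r^3$. If $|x-z|=r$, then $Q_r\gamma(x)\le e\,Q_r\gamma(z)$, and so
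\[
\gamma(x)\le e\,\gamma(z)+e\,\eta(z)+\eta(x).
\]
Since $v\le1$, it follows that $(\gamma,K_rv)\le Cd^{4-q}r^{-2}$. Summing over $r$ proves (\ref{claim}), because $q\ge5$.

\medskip
\noindent{\bf 3rd step: the inversion.}
By (\ref{path1}) and (\ref{Pi}),
\[
(1+\Pi)J=(1-\nu)D+(1-D)E,\qquad\|E\|_0\le\frac1{20}+\frac Cd\ .
\]
Since $A^\si=B(1+\Pi)+(1-B)\Pi+\Delta$, this gives
\[
1-A^\si J=H-B(1-D)E-(1-B)\Pi J-\Delta J .
\]
By (\ref{maxreg}) and (\ref{claim}), the right side equals $H(1-X)$ with $\|X\|_0'\le\frac14+\frac Cd\le\frac12$. Therefore $\|(1-A^\si J)^{-1}\|_0'\le2/\nu$.

\medskip
\noindent{\bf 4th step: the weight.}
Write $a=a_j$. By convexity, $e^{ar}-1\le(a/a_i)e^{a_ir}$ for $i\le j$. So (\ref{central}) gives $[A]_a\le a\sum_i\delta_i/a_i\le a$. Hence
\[
[A^\si J]_a\le[A]_a\|J\|_a+\|A\|_0[J]_a\le8a\le\nu/4 .
\]
Conjugation by the function $e^{a|\cdot-x_0|}$ thus changes $A^\si J$ by at most $\nu/4$ in row norm. The conjugated inverse then has row norm at most $4/\nu$. Reading off its row $x_0$, for each $x_0$, we get $\|(1-A^\si J)^{-1}\|'_a\le4/\nu\le20/\mu_j$. Finally, (\ref{Adef}) implies
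\[
G=A+A\si J(1-A^\si J)^{-1}\si A .
\]
As $G$ is symmetric, $\|G\|_a\le2+160/\mu_j\le200/\mu_j$.
\qed

\noindent{\bf Proof of Proposition~\ref{mainprop}:}
Property (H) holds at $t=-1$. In a fixed volume, $G$ at fixed $h$ is Lipschitz in $t$, uniformly in $h$ and $\si$. So (H) is preserved under increasing limits of times. If it holds up to a time $s<t$, then Lemma~\ref{improve} gives its bounds at $s$ with a factor two to spare. It therefore holds slightly beyond $s$. On passing to the next segment the requirements only become weaker.
\qed

\subsection{The effective potential and the critical point}\label{critsec}

In this subsection $\si=1$, and the real numbers $h,y,m$ stand for constant configurations in the direction $e_1$. Suppose that the path of depth $j$ is admissible for all $\beta$ in a compact interval $I_j$ and all large $L$. Let $P_j(\beta,h)$ be the infinite volume pressure for the coupling $J_j$, and put
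\[
U_j(m)=\sup_h\big(hm-P_j(\beta,h)\big)-\tfrac12\mu_jm^2,\qquad|m|<\sqrt n .
\]

\begin{Lemma}\label{potential}
There are smooth functions $r_j,g_j$ on $I_j$ such that
\begin{align}
U_j(m)-U_j(0)&=\tfrac12r_jm^2+\tfrac14g_jm^4+O(m^6)&&\mbox{for }|m|\le c,\label{Uloc}\\
U_j(m)-U_j(0)&\ge\tfrac12r_jm^2+cm^4&&\mbox{for }|m|<\sqrt n .\label{Uglob}
\end{align}
Here $r_j$ is the uniform limit, as $L\to\infty$, of $(1+\varpi)^{-1}-\beta$ at $t=j$. In the $C^2$ norm on $I_j$ one has $r_j=1-\beta+O(1/d)$ and $g_j=\frac1{n+2}+O(1/d)$. For $j\geq1$, each of $r_j$, $g_j$ and $P_j(\cdot,0)$ differs from its predecessor by $O(\delta_j)$ in that norm.
\end{Lemma}

\pf
We first work in finite volume. Let $u(y)=w(y)+\Om(y,1)/|\La|$, and let $u_i$ be its $i$-th derivative at $0$. The function $u$ is even, $u_2=1+\varpi$, and $u_0$ is the pressure at zero field. By (\ref{central}), the first six derivatives of $u-w$ are $O(1/d)$.

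We have $m=u'(y)$ and $y=h+(\beta-\mu_j)m$, and both are increasing in $h$. Therefore
\[
U_j'(m)=h-\mu_jm=y-\beta m .
\]
Inverting $m=u'(y)$ near $0$ gives (\ref{Uloc}), with $r_j=u_2^{-1}-\beta$ and $g_j=-u_4/(6u_2^4)$. For $y\ge0$, (\ref{single}) gives
\[
m\le u_2y-yv(y)+\frac Cd\min(y^3,y)\le u_2y-\tfrac12yv(y).
\]
Hence $y\ge m/u_2+cm^3$, which gives (\ref{Uglob}). The $C^2$ bounds follow from (\ref{central}).

The finite volume pressures converge, since $J_j$ has finite range. By (\ref{flowW}) and (\ref{cumul}), all their derivatives in $(\beta,h)$ are bounded uniformly in $L$, so the derivatives converge too. All the statements therefore pass to the limit.
\qed

We now construct nested intervals $I_j=[\frac12,b_j]$ on which the path of depth $j$ is admissible for large $L$, and such that
\begin{equation}\label{endpoint}
r_j(b_j)=-\tfrac12\mu_j+O(\delta_j).
\end{equation}
Note that $\delta_j/\mu_j^2\le C/d$ for all $j$.

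Take $b_0=1+\mu_0/2$. As long as the path is admissible on segment $0$, (\ref{dyson}) gives $1/\chi(t)\ge\mu_0/2-C/d>\mu_0/4$. By continuity of $\chi(t)$, it is admissible on the whole segment, and (\ref{endpoint}) holds for $j=0$.

Given $I_j$, the function $r_j$ is strictly decreasing, and positive at $\frac12$. By (\ref{endpoint}) there is a unique $b_{j+1}<b_j$ with $r_j(b_{j+1})=-\mu_{j+1}/2$. Let $\beta\in I_{j+1}$. As long as the path is admissible on segment $j+1$, (\ref{central}) and (\ref{dyson}) give
\[
\frac1{\chi(t)}\ge r_j(\beta)+\mu_{j+1}-C\delta_{j+1}-o(1)>\frac{\mu_{j+1}}4\ ,
\]
where $o(1)$ refers to $L\to\infty$. By continuity the path of depth $j+1$ is admissible, and (\ref{endpoint}) propagates.

Define $\beta_c=\lim_jb_j$. By (\ref{endpoint}) and $|r_j'|\le2$, we have $r_j(\beta_c)\to0$. Summing the increments, and then using (\ref{endpoint}) again, we get
\begin{equation}\label{atcrit}
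|r_j(\beta_c)|\le C\delta_{j+1},\qquad b_j-\beta_c\ge\mu_j/5 .
\end{equation}
In particular $\beta_c=1+O(1/d)$.

By Lemma~\ref{potential}, the Taylor coefficients at $\beta_c$ of $r_j$, $g_j$ and $P_j(\cdot,0)$, up to second order, converge with errors $O(2^{-10j})$. Their second derivatives are equicontinuous at $\beta_c$, because each function is smooth and the increments are summable in $C^2$. Put $c_2=-\lim r_j'(\beta_c)$ and $c_4=\lim g_j(\beta_c)$, and let $P_*$ be the limiting Taylor polynomial of $P_j(\cdot,0)$. Then, as $j\to\infty$,
\begin{equation}\label{limits}
r_j=c_2(\beta_c-\beta)+o(\mu_j),\qquad g_j=c_4+o(1),\qquad-U_j(0)=P_*(\beta)+o(\mu_j^2),
\end{equation}
uniformly for $\beta\in I_j$ with $|\beta-\beta_c|\le2\mu_j$.

\section{The high temperature regime}

\subsection{The clustering estimate}

Let $\frac12\le\beta<\beta_c$, and let $j\ge0$ be the least integer with $\mu_j\le\beta_c-\beta$. By (\ref{atcrit}) and $r_j'\le-\frac12$, we have $r_j(\beta)\ge\mu_j/3$. Consider the closed path of depth $j+1$. As long as it is admissible on its last segment,
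\[
\frac1{\chi(t)}\ge r_j(\beta)-C\delta_{j+1}-o(1)>\frac{\mu_{j+1}}4\ .
\]
So for large $L$ it is admissible all the way to $J=\beta D$. For $\beta<\frac12$ the same holds for the closed path of depth $0$, on which $1/\chi(t)\ge\frac12-C/d$.

Proposition~\ref{mainprop} and (\ref{cumul}) now bound the cumulants for the coupling $\beta D^\si$, for all $h$ and $\si$. Embed a finite subset of $\Z^d$ in a large torus, and let $\si$ be its indicator function. Since $\mu_{j+1}\ge c(\beta_c-\beta)$, this gives the estimate of Theorem~\ref{thmclust}.

A boundary condition on a box acts as a bounded field on its boundary sites. Interpolate linearly between two such fields. The derivative of a fixed moment of the spins is a sum of products of cumulants, one of which has an extra argument summed over the boundary. By the clustering estimate, this derivative is exponentially small in the distance to the boundary. The Gibbs state is therefore unique, and Theorem~\ref{thmclust} is proved.
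\qed

\subsection{The two-point function}

By uniqueness and uniform exponential decay, the two-point functions of the torus converge in $l^1$ to that of the Gibbs state. At the end of the closed path, (\ref{Pi}) and (\ref{dyson}) give
\[
\frac1{\hat G(\xi)}-\frac1\chi=\beta(1-\hat D(\xi))+\frac{(1-\hat D(\xi))\hat E_\Pi(\xi)}{(1+\varpi)(1+\hat\Pi(\xi))}\ .
\]
This yields the second assertion of Theorem~\ref{thmchi}. Also $1/\chi(\beta)=r_j(\beta)+O(\delta_{j+1})$ by (\ref{central}). For $\beta$ close to $\beta_c$ we have $\mu_j\le\beta_c-\beta<2\mu_j$, so the first assertion follows from (\ref{limits}).
\qed

\section{The critical and low temperature regimes}\label{lowsec}

\subsection{Removal of the regularization}

For $\beta\ge\beta_c$ we cannot close the path. We compare the true model with the regularized one by means of the infrared bound instead.

\begin{Lemma}\label{variational}
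For $\beta\in I_j$, $h\ge0$ and $M=M(\beta,h)$,
\[
\sup_m\big(hm-U_j(m)\big)\le P(\beta,h)\le hM-U_j(M)+C\delta_{j+1}.
\]
\end{Lemma}

\pf
The kernel $R=\mu_jD^{\ell_j}$ is positive semidefinite, since $\ell_j$ is even. Given $m$, choose the constant field $h'$ for which the model with coupling $J_j$ has magnetization $m$. Jensen's inequality in that model gives
\[
W_{\beta D}(h)\ge W_{J_j}(h')+\big\langle\tfrac12(S,RS)+(h-h',S)\big\rangle
\ge W_{J_j}(h')+|\La|\big(\tfrac12\mu_jm^2+(h-h')m\big).
\]
Letting $L\to\infty$ proves the lower bound.

For the upper bound, suppose first that $h>0$ and that $P(\beta,\cdot)$ is differentiable at $h$. By rotation invariance, the pressure is then differentiable at $he_1$ as a function on $\R^n$. So the empirical mean of the spins converges in probability to $Me_1$. By (\ref{IR}), in the true model,
\[
\limsup_{L\to\infty}\frac{\langle(S,RS)\rangle}{|\La|}
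\le\mu_jM^2+\frac{n\mu_j}\beta\int\frac{\hat D(\xi)^{\ell_j}}{1-\hat D(\xi)}\frac{d\xi}{(2\pi)^d}\ .
\]
The integral equals $\sum_{\ell\ge\ell_j}D^\ell(0)$. By Lemma~\ref{heat}, the last term is thus at most $C\delta_{j+1}$. Jensen's inequality, now in the true model, gives for every $h'$
\[
P_j(\beta,h')\ge P(\beta,h)+(h'-h)M-\tfrac12\mu_jM^2-C\delta_{j+1}.
\]
Optimizing over $h'$ gives the upper bound.

A general $h\ge0$ is a decreasing limit of points of differentiability. The bound passes to the limit because $M$ is right continuous and $U_j$ is continuous on $(-\sqrt n,\sqrt n)$. Here $M<\sqrt n$, since each spin sees a bounded local field.
\qed

\subsection{The magnetization}

We first prove the asymptotic formulas of Theorem~\ref{thmmag}. For small $\rho>0$ choose $j$ with $5\rho\le\mu_j<10\rho$. Then $\beta\in I_j$ by (\ref{atcrit}). Consider
\[
\Phi(x)=\rho^{-2}\big[h\sqrt\rho\,x-U_j(\sqrt\rho\,x)+U_j(0)\big],\qquad 0\le x<\sqrt{n/\rho}\ .
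\]
Along any sequence with $\rho\to0$, we may pass to a subsequence on which $(\beta-\beta_c)/\rho\to\theta$ and $h/\rho^{3/2}\to\eta\geq0$. By (\ref{Uloc}) and (\ref{limits}), $\Phi$ converges locally uniformly to
\[
\tfrac12c_2\theta x^2-\tfrac14c_4x^4+\eta x .
\]
This function has a unique maximizer on $[0,\infty)$, which is also the limit of $m_*/\sqrt\rho$. By (\ref{Uglob}) we have $\Phi(x)\le x+Cx^2-cx^4$. By Lemma~\ref{variational}, the point $M/\sqrt\rho$ maximizes $\Phi$ up to an error $C\delta_{j+1}/\rho^2\to0$. It therefore converges to the same maximizer, and $M=m_*+o(\sqrt\rho)$. The formula for $P$ follows from Lemma~\ref{variational} and (\ref{limits}).

It remains to locate the ordered phase. Letting $h\downarrow0$ at $\beta=\beta_c$ gives $M(\beta_c,0)=0$. For $\beta<\beta_c$, the pressure is even and smooth in $h$ by Theorem~\ref{thmclust}, so again $M(\beta,0)=0$.

If $\beta_c<\beta\le b_0$, choose $j$ with $b_{j+1}<\beta\le b_j$. Then $r_j(\beta)<-\mu_j/4$. By (\ref{Uloc}), $\inf U_j\le U_j(0)-c\mu_j^2$. Since $C\delta_{j+1}<c\mu_j^2$, Lemma~\ref{variational} with $h=0$ excludes $M(\beta,0)=0$.

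If $\beta>b_0$, we use the argument of~\cite{FSS}. Sum (\ref{IR}) over $\xi$ and pass to the limit as in Lemma~\ref{variational}. This gives
\[
n\le M(\beta,0)^2+\frac n\beta\sum_{\ell\ge0}D^\ell(0)\le M(\beta,0)^2+\frac n\beta\Big(1+\frac Cd\Big).
\]
As $b_0=1+\mu_0/2>1+C/d$, we get $M(\beta,0)>0$. Theorem~\ref{thmmag} is proved.
\qed

\section{The expansion of the critical point}

By Theorem~\ref{thmmag}, $\beta_c$ does not depend on the integer $q$ used to construct it. Fix any $q\ge5$ and let $d$ be large. By Lemma~\ref{diagrams} and (D2), at the end of segment $0$ we have
\[
\varpi=\mathcal Q(\beta,1/d)+O(d^{-q}),
\]
where $\mathcal Q$ is a polynomial, independent of $d$ and $L$, with $\mathcal Q(\beta,0)=0$. The case $j=0$ of (\ref{atcrit}) now reads
\[
\beta_c\big(1+\mathcal Q(\beta_c,1/d)\big)=1+O(d^{-q}).
\]
By the implicit function theorem, $\beta_c$ differs by $O(d^{-q})$ from a function of $1/d$ which is analytic at $0$. The coefficients of an asymptotic expansion are unique, so those obtained for different $q$ agree. This proves Theorem~\ref{thmexp}.
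\qed

\begin{Remark}
By (D2), only diagrams with at most four edges matter up to order $d^{-2}$. They give $\varpi=-\beta^2(2d)^{-1}+\frac2{n+2}\beta^3(2d)^{-2}+O(d^{-3})$, and hence
\[
\frac1{\beta_c}=1-\frac1{2d}-\Big(1+\frac n{n+2}\Big)\frac1{(2d)^2}+O(d^{-3}).
\]
This agrees with the series of~\cite{FG,GF}.
\end{Remark}

\end{document}
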